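\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\G}{\mathb{G}}
\renewcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ch}{\mathfrak{h}}
\newcommand{\ck}{\mathfrak{k}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Def}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Analyticity in stratified groups]
{Analyticity of intrinsically regular sets and of Lipschitz mappings in stratified groups}
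\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Pansu's notion of differentiability \cite{Pan} leads to a Differential Calculus for mappings from a stratified group $\G$ to a graded group $\M$. Magnani \cite{Mag} proved an implicit function theorem and a rank theorem for continuously P-differentiable mappings. Through them he defined the $(\G,\M)$-regular sets, which are level sets in $\G$ or images in $\M$. How regular these sets are was left open. For $\M=\R$ they can be fractal, as Kirchheim and Serra Cassano showed in the Heisenberg group \cite{KSC}; further irregular level sets are studied in \cite{Koz}.

We show that a condition of linear algebra on the P-differential forces these sets to be real analytic. The condition is sharp for level sets with targets of step two, and its real form is sharp for Legendrian submanifolds. We also prove partial analyticity for mappings that are merely Lipschitz, with no injectivity assumption.

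Let $\cG=V_1\oplus\cdots\oplus V_\iota$ and $\cM=W_1\oplus\cdots\oplus W_\upsilon$ be the algebras of $\G$ and $\M$. Linear forms on a first layer are extended by zero to the other layers. Throughout, $\Omega\subset\G$ is open.

\begin{Def}{\rm
Let $L:\cG\lra\cM$ be an h-homomorphism, that is, a homomorphism commuting with dilations, and let $E\subset W_1$ be a subspace. A {\em characteristic} of $L$ is a pair of nonzero elements $\xi\in V_1^*\otimes\C$ and $v\in E\otimes\C$ such that
\[
[LX,v]=0\qquad\mbox{for every $X\in\cG\otimes\C$ with $\xi(X)=0$.}
\]
We say that $L$ is of {\em finite type} if it has no characteristics. A mapping $f:\Omega\lra\M$ is {\em adapted} if $Df(x)_{|V_1}$ is a.e.\ constant modulo $E$.
}\end{Def}

The main case is $E=W_1$, where every mapping is adapted. Smaller subspaces serve to treat graphs. By compactness of projective spaces, both finite type and the absence of real characteristics are open conditions on $L$.

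\begin{The}[Analyticity]\label{main}
Let $f:\Omega\lra\M$ be adapted and continuously P-differentiable. If $Df(x_0)$ is of finite type, then $f$ is real analytic near $x_0$. Among such mappings, the germ of $f$ at $x_0$ is determined by a finite jet.
\end{The}

A stratified group $\M$ is {\em rigid} if $\ad v$ has rank at least two for every nonzero $v\in W_1\otimes\C$. Equivalently, its smooth contact vector fields form a finite dimensional space, \cite{Tan}, \cite{DR}, \cite{OW}. Examples are the noncommutative free stratified groups other than the first Heisenberg group, \cite{War}, and the H-type groups with centre of dimension at least three, \cite{Rei}.

We call {\em submersion} a continuously P-differentiable mapping with surjective P-differential. The $(\G,\M)$-regular sets of $\G$ are locally level sets of submersions whose P-differential is an {\em h-epimorphism}, namely has an h-homomorphism as right inverse.

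\begin{The}[Level sets]\label{level}
Let $\M$ be a stratified group.
\begin{enumerate}
\item If $\M$ is rigid, then every submersion from an open subset of any stratified group to $\M$ is real analytic, and its level sets are real analytic submanifolds.
\item If $\ad v$ has rank at most one for some nonzero real $v\in W_1$, then for some $\G$ there is a $(\G,\M)$-regular set of $\G$ that is not a $C^2$ submanifold.
\item If $\M$ has step at most two, then all level sets of all submersions to $\M$ are $C^\infty$ submanifolds if and only if $\M$ is rigid.
\end{enumerate}
\end{The}

The $(\G,\M)$-regular sets of $\M$ are locally images of continuously P-differentiable embeddings whose P-differential has an h-homomorphism as left inverse. Their homogeneous tangent cones are the images of these P-differentials.

\begin{The}[Image sets]\label{image}
Let $S$ be a $(\G,\M)$-regular set of $\M$ with homogeneous tangent cone $H=\exp\ch$ at $x_0$. For $\K=\R$ or $\K=\C$, consider the condition
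\begin{itemize}
\item[$(*_\K)$] every $v\in W_1\otimes\K$ that commutes with an ideal of codimension one of $\ch\otimes\K$ belongs to $\ch\otimes\K$.
\end{itemize}
If $(*_\C)$ holds, or if $H$ is commutative and $(*_\R)$ holds, then $S$ is a real analytic submanifold near $x_0$. If $(*_\R)$ fails, then some $(\G,\M)$-regular set of $\M$ has tangent cone $H$ at $e$ and is not $C^2$ near $e$.
\end{The}

The $(\R^k,\M)$-regular sets are the $C^1$ Legendrian submanifolds of $\M$, \cite{Mag}. Theorem~\ref{image} therefore identifies, in every graded group, the tangent planes that force such a submanifold to be analytic. For instance, all $C^1$ Legendrian surfaces of the complexified Heisenberg group are analytic.

For a Lipschitz mapping, P-differentiability at a point gives no control of the oscillation of $Df$ on small sets nearby. Nevertheless we have the following

\begin{The}[Lipschitz mappings]\label{lip}
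Let $f:\Omega\lra\M$ be Lipschitz.
\begin{enumerate}
\item If $f$ is adapted and $Df$ takes values a.e.\ in a closed set of h-homomorphisms of finite type, then $f$ is real analytic on a dense open subset of $\Omega$.
\item If $\M$ is rigid and $f$ is P-differentiable at $x_0$, with $Df(x_0)$ an h-epimorphism, then every neighbourhood of $x_0$ contains a ball on which $f$ is a real analytic submersion.
\end{enumerate}
\end{The}

The second statement makes no assumption on the rank of $Df$ away from $x_0$. The first applies to Lipschitz quotient mappings onto rigid groups, since their P-differentials are uniformly surjective. By contrast, elliptic systems can have Lipschitz solutions that are nowhere $C^1$, \cite{MS}.

The closest earlier results concern homeomorphisms between open subsets of a single group. Capogna and Cowling \cite{CC} proved that 1-quasiconformal mappings are smooth. Austin \cite{Aus}, in the free group of rank two and step three, and Lelmi \cite{Lel}, in all rigid groups, proved smoothness of contact diffeomorphisms of Euclidean class $C^1$. Kleiner, M\"uller and Xie \cite{KMX} conjectured that quasiconformal mappings of rigid groups are smooth. The method of \cite{Aus} and \cite{Lel} transports contact vector fields by the mapping, which is not possible for submersions or embeddings.

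We compare a mapping with its own left translates instead. This avoids any use of the variety of h-homomorphisms, which may be singular. Smoothness then follows by the scaling method of Simon \cite{Sim}, combined with Young integration \cite{You}. Lemma~\ref{finite} is a version for h-homomorphisms of the finiteness criterion of \cite{Tan}, \cite{DR}, \cite{OW}. In the Lipschitz case we work at an extreme value of $Df$. Extreme gradients are a classical tool for differential inclusions, \cite{Kir}, and were used for quasi-isometries of nilpotent groups in \cite{Bur}.

Our results leave two questions open. We do not prove that the singular set in Theorem~\ref{lip}(1) is empty, or even negligible. Moreover, outside the cases covered by Theorems~\ref{level} and~\ref{image}, we do not decide the regularity when there are complex characteristics but no real ones.

Section~\ref{prel} collects the notation. Section~\ref{tech} studies the linearized contact equations. Theorem~\ref{main} is proved in Section~\ref{anal}, Theorem~\ref{lip} in Section~\ref{lipsec}, and Theorems~\ref{level} and~\ref{image} in Section~\ref{sets}.

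\section{Preliminaries and definitions}\label{prel}

We use exponential coordinates and fix scalar products on $\cG$ and $\cM$. Linear mappings carry the Hilbert--Schmidt norm, and $|L|$ is the norm of $L_{|V_1}$. On $\G$ we use the Carnot--Carath\'eodory distance $d$, with $d(x)=d(e,x)$, balls $B(x,r)$ and $B_r=B(e,r)$. The homogeneous dimension of $\G$ is $Q$, and $[\,\cdot\,]_\alpha$ is the H\"older seminorm for $d$.

Elements of $\cG$ act as left invariant vector fields, and $Y^R$ is the right invariant field associated with $Y$. The horizontal gradient is $\nabla$. A function on $\G$ is {\em affine} if it is a constant plus a linear function of the first layer. That linear function is its {\em slope}. Two elementary facts will be used, see Chapter~1 of \cite{FS}.
\begin{itemize}
\item[(A)] A Euclidean derivative of order $k$ is a combination, with polynomial coefficients, of homogeneous left invariant operators of degree at least $k$.
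\item[(B)] A test function with zero integral is a sum of horizontal derivatives of test functions.
\end{itemize}

For $f:\Omega\lra\M$ we write $\log f=F_1+\cdots+F_\upsilon$, with $F_j\in W_j$, and $u=F_1$. The first layer of $L(x)$ is denoted by $L_1(x)$.

\begin{Def}{\rm
A mapping $f$ is {\em $\Lambda$-contact} if, for every unit speed horizontal curve $c$ in $\Omega$, the curve $f\circ c$ is horizontal and $u\circ c$ is $\Lambda$-Lipschitz.
}\end{Def}

Along $c$, horizontality means that
\begin{equation}\label{lift}
dF_j=P_j(F_1,\ldots,F_{j-1})\,du,\qquad j=2,\ldots,\upsilon,
\end{equation}
where the polynomials $P_j$ are the coefficients of the horizontal left invariant fields of $\M$. By \cite{Pan} and Sections~4 and~5 of \cite{Mag}, Lipschitz mappings are $\Lambda$-contact for some $\Lambda$ and are a.e.\ P-differentiable, with $Df_{|V_1}=\nabla u$. Continuously P-differentiable mappings are locally Lipschitz.

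By \eqref{lift}, a $\Lambda$-contact mapping on a connected set is determined by $u$ and by one value. The class is closed under locally uniform limits and under the rescalings
\[
f_{x,r}(y)=\delta_{1/r}\big(f(x)^{-1}f(x\delta_ry)\big),
\]
whose first layer is $u_{x,r}(y)=\big(u(x\delta_ry)-u(x)\big)/r$. Hence, if $\Lambda$-contact mappings $f_n$ fix $e$ and their first layers converge to $L_1$, then $f_n\to L$. Finally, a $\Lambda$-contact mapping with continuous $\nabla u$ is continuously P-differentiable, by Theorem~1.1 of \cite{Mag}.

Let $L$ be an h-homomorphism and write a $\Lambda$-contact mapping as $f(x)=L(x)\exp w(x)$. For $X\in V_1$ the contact property reads
\[
e^{-\ad w}LX+\frac{1-e^{-\ad w}}{\ad w}\,Xw=LX+Xw_1.
\]
Writing $z/(1-e^{-z})=1+\sum_{n\geq1}b_nz^n$, we obtain
\begin{equation}\label{key}
\cE_Lw(X):=Xw-Xw_1+[LX,w]=\sum_{n\geq1}b_n(\ad w)^nXw_1.
\end{equation}
The components of the linear operator $\cE_L$ are $Xw_{j+1}+[LX,w_j]$, for $j\geq1$. From now on $E$ is fixed, and $\cE_L$ is applied to functions $w$ whose first layer takes values in $E$.

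\section{Technical lemmata}\label{tech}

\begin{Lem}\label{finite}
Let $L$ be of finite type. There is $k_0\geq2$ such that for every homogeneous left invariant operator $T$ of degree at least $k_0$ we have an identity
\begin{equation}\label{ident}
Tw_1=S_T\,\cE_Lw
\end{equation}
for all distributions $w$, where $S_T$ is a left invariant differential operator. The identity is homogeneous if $w_j$ has weight $-j$ and each horizontal derivative has weight one.
\end{Lem}

{\sc Proof.}
Let $U$ be the complex enveloping algebra of $\cG$. Let $\cN$ be the quotient of the free $U$-module on the scalar components of $w$ by the submodule generated by the components of $\cE_Lw$. This module is graded and finitely generated. It suffices to prove that $\dim\cN<\infty$.

The quotient $\cN_0=\cN/[\cG,\cG]\cN$ is a module over the polynomial ring generated by $V_1$. Suppose that it is infinite dimensional. Then its support contains some $\xi\neq0$. This gives $v_1\in E\otimes\C$ and $v_j\in W_j\otimes\C$, not all zero, with
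\[
\xi(X)\,v_{j+1}+[LX,v_j]=0\qquad\mbox{for all $X\in V_1$ and $j\geq1$.}
\]
In particular $v_1\neq0$. On the span of the $v_j$, the operators $\ad LX$ with $X\in V_1$ are the multiples by $\xi(X)$ of a single operator. They commute, so $[\cG,\cG]$ acts trivially on this span. Thus $(\xi,v_1)$ is a characteristic, contrary to our hypothesis.

Now choose homogeneous ideals $[\cG,\cG]=I_0\supset I_1\supset\cdots\supset\{0\}$ such that $I_i=\R Z_i\oplus I_{i+1}$, with $Z_i$ homogeneous and central modulo $I_{i+1}$. Set $\cN_i=\cN/I_i\cN$, and assume that $\cN_i=\cN_{i+1}/Z_i\cN_{i+1}$ is finite dimensional. The grading is bounded below, so $\cN_{i+1}$ is finitely generated over $\C[Z_i]$.

The algebra $\cG$ acts linearly on the finite dimensional $\C(Z_i)$-vector space $\cN_{i+1}\otimes\C(Z_i)$. There $Z_i$ is a nonzero scalar. It is also a sum of commutators, hence has trace zero. The space therefore vanishes, and $\cN_{i+1}$ is a finitely generated torsion module. So it is finite dimensional, and we conclude by induction. $\Box$

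\begin{Def}{\rm
We say that $L$ has the {\em Liouville property} if $w_1$ is constant whenever $w$ is a continuous solution of $\cE_Lw=0$ on $\G$ and $w_1(x)=o(d(x))$ at infinity.
}\end{Def}

If $L$ is of finite type, then \eqref{ident} and (A) show that $w_1$ is a polynomial for every solution. Hence $L$ has the Liouville property.

The next lemma produces solutions from finite differences of contact mappings. For a finite sequence $g^0,\ldots,g^k$ we write $\Delta g^i=g^{i+1}-g^i$.

\begin{Lem}\label{linear}
Let $k\geq1$, $0<\gamma<1/k$ and $\alpha_m=1-m\gamma$. Let $f_n^0,\ldots,f_n^k$ be $\Lambda$-contact mappings that fix $e$, are defined on balls exhausting $\G$, and converge locally uniformly to $L$. Let $0<\tau_n\leq1$ and $t_n>0$ satisfy $\tau_n^k/t_n\to0$. Assume that on every ball
\[
[\Delta^mu_n^i]_{\alpha_m}=O(\tau_n^m)\quad(1\leq m<k,\ i+m\leq k),
\qquad [\Delta^ku^0_n]_{\alpha_k}=O(t_n),
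\]
and that $t_n^{-1}\Delta^ku_n^0$ converges locally uniformly to an $E$-valued function $v$. Then $v=w_1$ for a continuous solution $w$ of $\cE_Lw=0$ on $\G$.
\end{Lem}

{\sc Proof.}
We restrict all functions to a unit speed horizontal curve $c$ issuing from $e$. Constants depend on $c$ only through its length. Young's inequality \cite{You} states that
\[
\Big\|\int_0^{\,\cdot}g\,dh\Big\|_{C^\beta}\leq C\,\|g\|_{C^\alpha}\|h\|_{C^\beta}
\qquad\mbox{if }\alpha+\beta>1,
\]
where the exponent one means Lipschitz. Notice that $\alpha_l+\alpha_m>1$ when $l+m\leq k$. By \eqref{lift} and the discrete Leibniz rule,
\begin{equation}\label{leib}
\Delta^mF^i_j=\sum_{l=0}^m\binom ml\int\Delta^{m-l}P_j(F)^{i+l}\;d\Delta^lu^i.
\end{equation}
Induction on $j$ shows that $\Delta^mF_j$ and $\Delta^mP_j(F)$ are $O(\tau_n^m)$ in $C^{\alpha_m}$ for $m<k$.

Expand $\Delta^kP_j(F)$ monomial by monomial. The terms in which all $k$ differences fall on one factor add up to $A_{n,j}\Delta^kF$. Here $A_{n,j}$ is uniformly Lipschitz and converges uniformly to $DP_j(L\circ c)$. The other terms are $O(\tau_n^k)$ in $C^{\alpha_k}$. So are the terms of \eqref{leib} with $m=k$ and $0<l<k$. Hence $G_n=t_n^{-1}\Delta^kF_n^0$ satisfies
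\[
G_{n,j}=\int A_{n,j}G_n\,du_n^0+\int P_j(F_n^k)\,dG_{n,1}+o(1)
\qquad\mbox{in }C^{\alpha_k}.
\]
Only layers below $j$ appear on the right. By induction $G_{n,j}$ is bounded in $C^{\alpha_k}$ and converges uniformly. Indeed, in the first integral the derivatives of $u_n^0$ converge weakly$^*$, and in the second we integrate by parts. Since $c$ is arbitrary, $G_n$ converges to a continuous function $G$ on $\G$, with $G_1=v$. Along every $c$ we have
\begin{equation}\label{var}
G_j=\int DP_j(L\circ c)\,G\;d(L_1\circ c)+\int P_j(L\circ c)\,dG_1.
\end{equation}

Let $w(x)\in\cM$ be the left translate to $e$ of the tangent vector $G(x)$ at $L(x)$. Then $w_1=v$. Approximate $v\circ c$ uniformly by smooth curves $h$ with $h(0)=0$. Let $\Gamma_s$ be the horizontal curve from $e$ with first layer $L_1\circ c+sh$. Its variation at $s=0$ solves \eqref{var} with $h$ in place of $G_1$. Therefore $w^h=(\Gamma_s^{-1}\partial_s\Gamma_s)_{|s=0}$ converges uniformly to $w\circ c$. The Maurer--Cartan equation gives
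\[
\dot w^h+[L\dot c,w^h]=\dot h\in W_1.
\]
In the limit, $\frac d{dt}w_{j+1}+[L\dot c,w_j]=0$ along $c$, which proves that $\cE_Lw=0$. $\Box$

\section{Analyticity of P-differentiable mappings}\label{anal}

\begin{Pro}\label{smooth}
Let $f:\Omega\lra\M$ be adapted and continuously P-differentiable. If every $Df(x)$ has the Liouville property, then $f$ is of class $C^\infty$.
\end{Pro}

{\sc Proof.}
Fix $Y\in\cG$ and an integer $K$, and set $\gamma=1/(K+1)$. Let $\Delta_tu(x)=u(\exp(tY)x)-u(x)$. We prove by induction on $k\leq K$ that, locally in $\Omega$ and for small $t>0$,
\begin{equation}\label{diff}
\sup|\Delta_t^ku|+[\Delta_t^ku]_{1-k\gamma}\leq Ct^k.
\end{equation}
This holds for $k=0$. Assume it for all orders less than $k$, and set $v_t=t^{-k}\Delta_t^ku$, $\alpha=1-k\gamma$ and $p=k\iota+1$. Take a ball $B=B(x_0,R)$ with $R\leq1$ and $B(x_0,4R)\Subset\Omega$. With $\rho(x)=R-d(x,x_0)$, define the finite number
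\[
M_t=\sup\Big\{\rho(x)^p\,\frac{|v_t(x)-v_t(y)|}{d(x,y)^\alpha}\ \Big|\ x\in B,\ 0<d(x,y)\leq\frac{\rho(x)}2\Big\}.
\]
Let $\phi_0\in C_c^\infty(B_1)$ be nonnegative with integral one, and set $v^s(x)=\int v(x\delta_sz)\phi_0(z)\,dz$. This mollification commutes with $\Delta_t$. Since $|(Y^R)^ku^s|\leq Cs^{-k\iota}$, we have
\begin{equation}\label{moll}
|v_t^s|\leq Cs^{-k\iota}\qquad\mbox{on $B$, for $s\leq R$.}
\end{equation}
It thus suffices to bound $M_t$.

Suppose that $M_n=M_{s_n}\to\infty$, with $s_n\to0$. Choose $x_n,y_n$ realizing half of the supremum, and set $r_n=d(x_n,y_n)$ and $\rho_n=\rho(x_n)$. If $r_n\geq\theta\rho_n$ for a fixed $\theta>0$, we compare $v_{s_n}$ with its mollification at scale $\ep\rho_n$, where $\ep\leq1/4$. By \eqref{moll},
\[
M_n/2\leq C(\ep,\theta)+2^{p+1}(\ep/\theta)^\alpha M_n,
\]
which is impossible for small $\ep$ and large $n$. Hence $r_n/\rho_n\to0$.

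We may assume that $x_n\to x_\infty$. Let $f_n^i$ be the rescaling of $f$ at the point $\exp(is_nY)x_n$ and at scale $r_n$, for $0\leq i\leq k$. Since $\nabla u$ is continuous, $f_n^i\to L=Df(x_\infty)$. Set
\[
\tau_n=s_nr_n^{-\gamma},\qquad t_n=M_n\rho_n^{-p}\tau_n^k.
\]
On any ball and for large $n$, the inductive hypothesis gives $[\Delta^mu^i_n]_{1-m\gamma}\leq C\tau_n^m$ for $1\leq m<k$. The definition of $M_n$ gives $[\Delta^ku_n^0]_\alpha\leq2^pt_n$. Moreover $|\Delta^ku_n^0|\geq t_n/2$ at some point of the unit sphere. It follows that $t_n\to0$, $\tau_n^k/t_n\to0$ and $\tau_n\to0$.

A subsequence of $t_n^{-1}\Delta^ku_n^0$ converges to a nonconstant function $v$ that is $\alpha$-H\"older on $\G$. It is $E$-valued because $f$ is adapted. By Lemma~\ref{linear}, this contradicts the Liouville property, and \eqref{diff} is proved.

Thus $(Y^R)^ku\in L^\infty_{loc}$ for all $Y$ and $k$. If $(Y_i)$ is a basis of $\cG$, the operators $\sum_i(Y_i^R)^{2k}$ are elliptic, so $u$ is smooth. By \eqref{lift} and induction on $j$, the horizontal derivatives of $F_j$ are smooth. So are their commutators, and hence $F_j$ itself. $\Box$

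\vskip.2truecm
{\sc Proof of Theorem~\ref{main}.}
Let $L=Df(x_0)$. By Proposition~\ref{smooth}, $f$ is smooth near $x_0$. For $k\geq2$, let $U_k(x)$ be the list of the values $Tu(x)$, where $T$ runs through a basis of the left invariant operators of degree $k$. Let $U_1=\nabla u-L_{|V_1}$.

Fix $x$ near $x_0$ and write $f_{x,1}=L\exp w$. Then $w(e)=0$, and the derivatives of $w_1$ of degree $k$ at $e$ are $U_k(x)$. Let $T$ have degree $k\geq k_0$. Substitute the right hand side of \eqref{key} into \eqref{ident}, and use \eqref{key} again to eliminate all derivatives of the $w_j$ with $j\geq2$. This expresses $Tw_1$ as a polynomial in $w$ and in the derivatives of $w_1$. The polynomial is independent of $x$ and homogeneous of weight $k-1$, and each monomial has at least two factors.

Evaluate at $e$. The remaining variables $U_l(x)$ have weight $l-1\geq0$. So no $U_l$ with $l>k$ appears, and $U_k$ appears only multiplied by entries of $U_1$. We obtain
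\[
U_k=C_k(U_1)\,U_k+R_k(U_1,\ldots,U_{k-1}),\qquad C_k(0)=0,
\]
where $C_k$ and $R_k$ are polynomial. Near $x_0$ we solve these equations successively for $k_0<k\leq k_0+\iota$. Then $\mathcal U=(U_1,\ldots,U_{k_0})$ satisfies
\[
Z\,\mathcal U=\Psi(\mathcal U)Z\qquad\mbox{for every }Z\in\cG,
\]
where $\Psi$ is analytic and depends only on $L$ and $E$.

Along $t\mapsto x_0\exp(tZ)$ this is an ordinary differential equation, analytic in the parameter $Z$. Hence $\mathcal U$ is analytic near $x_0$ and is determined by $\mathcal U(x_0)$. The same holds for $u$, given $u(x_0)$, and for the other layers by \eqref{lift}, given $f(x_0)$. $\Box$

\section{Lipschitz mappings}\label{lipsec}

In this section we fix $\Lambda$ and an h-homomorphism $L$ of finite type. All mappings are $\Lambda$-contact and satisfy $\nabla u\equiv L_{|V_1}$ modulo $E$. We measure flatness by
\[
\eta(x,r)=\sup_{B_1}|u_{x,r}-L_1|,\qquad
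\beta(x,r)=\frac1r\,\min_{a\ {\rm affine}}\ \sup_{B(x,r)}|u-a|.
\]
The best affine approximations on $B(x,r)$ and on $B(x,2r)$ differ by at most $Cr\beta(x,2r)$ on the smaller ball. Their slopes differ by at most $C\beta(x,2r)$.

\subsection{Decay at flat scales}

\begin{Lem}\label{decay}
There are $\ep_1,C>0$ with the following property. Let $f$ be defined on $B_4$, let $r_0>0$ and set $h(x)=r_0+d(x)^2$. If $\eta(x,r)\leq\ep_1$ whenever $x\in B_2$ and $h(x)\leq r\leq1$, then
\[
\beta(x,r)\leq C\,\omega(x,r),\qquad \omega(x,r):=r^{1/2}+\big(h(x)/r\big)^{1/2},
\]
for all $x\in B_1$ and $0<r\leq1/2$.
\end{Lem}

{\sc Proof.}
Set $\rho(x)=2-d(x)$. Let $M$ be the supremum of $\rho\beta/\omega$ over $x\in B_2$ and $r\leq\rho(x)/2$. It is finite, since $\beta\leq\Lambda$ and $\omega\geq r_0^{1/4}$. If the statement fails, there is a sequence of mappings for which $\ep_1\to0$ and $M\to\infty$.

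Choose $(x_n,r_n)$ realizing half of the supremum. Then $\omega(x_n,r_n)/\rho(x_n)\to0$, hence $r_n/\rho(x_n)\to0$ and $h(x_n)/r_n\to0$. The rescalings $g_n$ at $(x_n,r_n)$ therefore converge to $L$ on $\G$.

Let $t_n=\beta(x_n,r_n)$. Subtract from the first layer of $g_n$ its best affine approximation on $B_1$, divide by $t_n$, and call the result $v_n$. We have $h(x_n\delta_{r_n}y)\leq2h(x_n)+2r_n^2d(y)^2$. So, for $y$ and $s$ bounded and $n$ large,
\[
\beta_{v_n}(y,s)\leq8\big(s^{1/2}+(1+d(y))\,s^{-1/2}\big).
\]
Summing over dyadic scales, we find that $|v_n|\leq CR^{3/2}$ on $B_R$ for $R\geq1$, and that the $v_n$ are locally uniformly $\frac12$-H\"older. A subsequence converges to a function $v$ with the same growth and with $\beta_v(e,1)=1$.

For $z\in\G$, apply Lemma~\ref{linear} with $k=1$ and $\gamma=1/2$ to $g_n$ and $(g_n)_{z,1}$. The affine parts cancel. Hence $v(z\,\cdot)-v$ is, up to a constant, the first layer of a solution. By Lemma~\ref{finite}, $Tv$ is invariant under left translations whenever $T$ has degree at least $k_0$. Thus all operators of degree greater than $k_0$ annihilate $v$, and $v$ is a polynomial by (A). Its growth forces it to be affine, which contradicts $\beta_v(e,1)=1$. $\Box$

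\subsection{Extreme differentials}

We fix a bounded open set $D\supset B_1$, numbers $\ep_0>0$ and $\lambda\geq0$, and a smooth function $\Xi\geq0$ on $\G\times\M$. We assume that the function $\Xi_0(y)=\Xi(y,L(y))$ on $D$ has compact support and equals one on $B_1$.

\begin{Def}{\rm
We say that $f$ is {\em dominated} by $L$ if the following holds. Whenever $g=m\,f_{x,r}$, with $m\in\M$, is defined near $\overline D$ and $\max_{\overline D}|g-L|<\ep_0$, we have
\begin{equation}\label{dom}
\int_D\Xi(y,g(y))\,\big(|Dg|^2-|L|^2\big)\,dy\leq\lambda\int_D\big(\Xi(y,g(y))-\Xi_0(y)\big)\,dy.
\end{equation}
}\end{Def}

This property is invariant under rescaling. It passes to locally uniform limits by weak lower semicontinuity.

\begin{Lem}\label{liou}
Let $f:\G\lra\M$ be dominated by $L$ and set $V=u-L_1$. If $|V(x)-V(y)|\leq C\,d(x,y)^{1/2}$ whenever $d(x,y)\geq1$, then $V$ is constant.
\end{Lem}

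{\sc Proof.}
Let $x\in\G$ and $R\geq1$. All estimates are uniform in $x$ and $R$, and norms are taken on an arbitrary fixed ball containing $D$. Let $\phi_0$ be as in Proposition~\ref{smooth}. Choosing $m\in\M$ one layer at a time, we can write
\[
g=m\,f_{x,R}=L\exp w,\qquad\int\phi_0\,w=0.
\]
Then $\nabla w_1(y)=\nabla V(x\delta_Ry)$ and $|w_1|\leq CR^{-1/2}$. By \eqref{key} and induction on $j$, we have $|\nabla w_j|\leq C\sum_{i<j}|w_i|$ for $j\geq2$. Using also the Poincar\'e inequality on balls \cite{Jer}, we get
\begin{equation}\label{layers}
\|w\|_\infty\leq CR^{-1/2},\qquad\|w\|_2\leq C\|w_1\|_2.
\end{equation}
Set $\nu=\|w\|_2^2+\|w\|_2\|\nabla w_1\|_2$. By \eqref{key}, $\|\cE_Lw\|_1\leq C\nu$.

For large $R$ inequality \eqref{dom} applies. We write $|Dg|^2-|L|^2=|\nabla w_1|^2+2\langle L,\nabla w_1\rangle$ and expand $\Xi(y,g(y))$ in $w$. This gives
\begin{equation}\label{cacc}
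\int_{B_1}|\nabla w_1|^2\leq C\,\Big|\int_D\Xi_0\nabla w_1\Big|+C\,\Big|\int\langle\zeta,w\rangle\Big|+C\nu,
\end{equation}
where $\zeta$ is a fixed $\cM$-valued test function.

Consider the statement
\[
\mathrm P(p):\qquad\|\nabla w_1\|_2^2=O(R^{-p}),\qquad
\int\psi\,\nabla w_1=O(R^{-p})\ \mbox{ for each }\psi\in C_c^\infty(\G).
\]
By covering, it is enough to check the first bound on $B_1$. Integration by parts, \eqref{layers} and \eqref{cacc} give $\mathrm P(1/2)$. We claim that $\mathrm P(p)$, with $p\geq1/2$, implies $\mathrm P(q)$ for $q=p+1/8$.

{\bf Step 1}: {\em the nonlinear terms.}
Let $\theta=R^{-1/4}$ and let $w_1^\theta$ be the mollification of $w_1$ at scale $\theta$. Then $\|w_1-w_1^\theta\|_2\leq C\theta R^{-p/2}$. For $X\in V_1$, apply (B) to $X^R\phi_0$. It shows that $Xw_1^\theta$ is the integral of $\nabla V$ against fixed test functions at scale $\theta R$. Hence $|\nabla w_1^\theta|\leq C(\theta R)^{-p}$. It follows that
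\[
\|w_1\|_2\leq C\big(R^{-p/2-1/4}+R^{-3p/4}\big)\leq CR^{-p/2-1/8},
\]
and so $\nu=O(R^{-q})$.

{\bf Step 2}: {\em the averages of the gradient.}
Suppose that $\psi$ annihilates the polynomials of Euclidean degree less than $k_0$. Then it is a sum of Euclidean derivatives of order $k_0$ of test functions. By (A) and \eqref{ident},
\begin{equation}\label{moments}
\Big|\int\psi\,\nabla w_1\Big|\leq C\|\cE_Lw\|_1=O(R^{-q}).
\end{equation}
Choose a test function $\phi$ such that $\int\phi P=P(e)$ for all polynomials $P$ of homogeneous degree at most $k_0\iota$. Set
\[
A_R(x)=\int\nabla V(x\delta_Ry)\,\phi(y)\,dy.
\]
By \eqref{moments}, $A_R-A_{2R}=O(R^{-q})$. Since $A_R\to0$, we get $A_R=O(R^{-q})$. For an arbitrary test function $\psi$ we have
\[
\int\psi\,\nabla w_1=\int\psi(y)A_R(x\delta_Ry)\,dy+\int(\psi-\psi*\phi)\,\nabla w_1,
\]
and \eqref{moments} applies to the last term. This proves the second bound in $\mathrm P(q)$.

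{\bf Step 3}: {\em the energy.}
Apply (B) to $\psi-(\int\psi)\phi_0$. It shows that $\int\psi\,w_j$ is a sum of terms $\int\psi'Xw_j$, with $X\in V_1$ and $\psi'$ a test function. For $j=1$ these are $O(R^{-q})$ by Step~2. For $j\geq2$, the function $Xw_j+[LX,w_{j-1}]$ is $O(R^{-q})$ in $L^1$. By induction on $j$ we get $\int\langle\zeta,w\rangle=O(R^{-q})$. Now \eqref{cacc} proves the claim.

Thus $\mathrm P(p)$ holds for some $p>Q$. Then $\int_{B_R}|\nabla V|^2\leq CR^{Q-p}\to0$, so $V$ is constant. $\Box$

\begin{Pro}\label{epsreg}
For every $0<\ep\leq\ep_1$ there is $\sigma>0$ with the following property. If $f:B_8\lra\M$ is dominated by $L$ and $\sup_{B_8}|u-L_1|\leq\sigma$, then $f$ is continuously P-differentiable on $B_1$, and $|Df-L|\leq C\ep$ there.
\end{Pro}

{\sc Proof.}
Call a pair $(x,r)$ {\em bad} if $x\in B_6$, $r\leq1$ and $\eta(x,r)>\ep$. A bad pair satisfies $r<2\sigma/\ep$. We show that, for small $\sigma$, no bad pair has its centre in $B_3$.

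Suppose otherwise, along a sequence of mappings with $\sigma_n\to0$. Start from such a pair. Replace $(x,r)$ by a bad pair $(y,s)$ with $s\geq2r$ and $d(x,y)\leq\sqrt s$, as long as one exists. The process ends, and the centre moves by at most $4\sqrt{2\sigma_n/\ep}$ in total. For large $n$ we reach a bad pair $(x_n,r_n)$, with $x_n\in B_4$, such that every bad pair $(y,s)$ satisfies
\[
s<2r_n+d(x_n,y)^2.
\]
Lemma~\ref{decay} therefore applies around $x_n$, with $r_0=2r_n$.

Fix $y\in\G$ and $s\geq1$. At scales comparable to $\sqrt{\sigma_n}$ we have $\eta\leq C\sqrt{\sigma_n}$. Summing the estimate of Lemma~\ref{decay} over the dyadic scales between $sr_n$ and $\sqrt{\sigma_n}$, we obtain
\[
\eta(x_n\delta_{r_n}y,\,sr_n)\leq C\sigma_n^{1/4}+C\Big(\frac{2+r_nd(y)^2}{s}\Big)^{1/2}.
\]
A subsequence of the rescalings at $(x_n,r_n)$ thus converges to a mapping on $\G$ that is dominated by $L$. It satisfies $\eta(y,s)\leq Cs^{-1/2}$ for all $y$ and all $s\geq1$, while $\eta(e,1)\geq\ep$. This contradicts Lemma~\ref{liou}.

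We can now apply Lemma~\ref{decay} around each $x\in B_1$ and let $r_0\to0$. This gives $\beta(x,r)\leq Cr^{1/2}$. The slopes of the best affine approximations converge uniformly as $r\to0$, so $\nabla u$ exists and is continuous on $B_1$. The bound on $Df-L$ follows from $\eta\leq\ep$. $\Box$

\vskip.2truecm
{\sc Proof of Theorem~\ref{lip}.}
Let $B\subset\Omega$ be a ball and let $\mathcal K$ be the essential range of $Df$ on $B$, a compact set of h-homomorphisms. It suffices to find $L\in\mathcal K$ of finite type that dominates $f_{|B}$ for some choice of $D,\ep_0,\lambda,\Xi$. Indeed, there are points $x_n\in B$ with $Df(x_n)\to L$, and hence radii $r_n$ with $f_{x_n,r_n}\to L$ on $B_8$. Proposition~\ref{epsreg} with small $\ep$ and Theorem~\ref{main} then give a ball in $B$ on which $f$ is analytic and $Df$ is close to $L$.

In case (1), choose $L\in\mathcal K$ of maximal norm. Then \eqref{dom} holds with $\lambda=0$ and with $\Xi$ a cut-off function of $y$ alone.

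In case (2) we take $E=W_1$ and centre $B$ at $x_0$. Let $H$ be a homogeneous subgroup that $Df(x_0)$ maps isomorphically onto $\M$, and identify $H$ with $\M$ in this way. For an h-homomorphism $L$ set $J(L)=\det(L_{|H})$.

Assume that $J(L)>0$. Then every $y\in\G$ is uniquely $nh$, with $n\in N=\ker L$ and $h\in H$. Choose nonnegative test functions $\chi$ on $N$ and $\psi$ on $\M$, equal to one on large sets, and define $\Xi(nh,m)=\chi(n)\psi(m)$. Let $D=U_NU_H$, where $U_N\subset N$ and $U_H\subset H$ are bounded open sets with $\operatorname{spt}\chi\subset U_N$ and $\operatorname{spt}\psi\subset L(U_H)$.

Let $g$ be Lipschitz near $\overline D$ and $\ep_0$-close to $L$, with $\ep_0$ small. Then each mapping $h\mapsto g(nh)$ on $U_H$ has degree one over $\operatorname{spt}\psi$. By the area formula \cite{MagA}, almost every value of this mapping has finitely many preimages, and at each of them the P-differential exists and is invertible. The local degree there is the sign of the determinant. The area formula and Fubini's theorem give
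\begin{equation}\label{degree}
\int_D\Xi(y,g)\,J(Dg)\,dy=\int\chi\int\psi=J(L)\int_D\Xi_0\,dy.
\end{equation}

We first apply \eqref{degree} with $L=Df(x_0)$ and $g=f_{x_0,r}$, for small $r$. It shows that $\max_{\mathcal K}J>0$. Now take $\mu>0$ large and let $L$ maximize $|L|^2+\mu J(L)$ on $\mathcal K$. Then $J(L)>0$, so $L$ is surjective. If $(\xi,v)$ were a characteristic of $L$, then $v$ would commute with a subspace of codimension at most one. Since $\M$ is rigid, $L$ is of finite type.

Every $g=m\,f_{x,r}$ coming from $f_{|B}$ satisfies
\[
|Dg|^2-|L|^2\leq\mu\big(J(L)-J(Dg)\big)\qquad\mbox{a.e.}
\]
Multiplying by $\Xi(y,g)$ and using \eqref{degree}, we obtain \eqref{dom} with $\lambda=\mu J(L)$. $\Box$

\section{Regularity of $(\G,\M)$-regular sets}\label{sets}

\subsection{Level sets}

Our examples rest on the following remark. Let $w$ be a $C^1$ solution of $\cE_Lw=0$ with values in a commutative homogeneous ideal of $\cM$. The right hand side of \eqref{key} then vanishes. Hence $f=L\exp w$ is contact, and so continuously P-differentiable.

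\vskip.2truecm
{\sc Proof of Theorem~\ref{level}.}
(1) As observed in the previous proof, a surjective h-homomorphism onto a rigid group is of finite type. Hence $f$ is analytic by Theorem~\ref{main}. By Taylor's formula, $f_{x,r}\to Df(x)$ in $C^1$ near $e$. The Euclidean differential of $f$ is therefore surjective, and the level sets are analytic submanifolds.

(2) If $v$ is central, set $\xi=0$ and $X_0=0$. Otherwise the centralizer of $v$ is $\ker\xi$ for some $\xi\in W_1^*$, and we choose $X_0\in W_1$ with $\xi(X_0)=1$. Let $v_1=v$ and $v_{j+1}=-[X_0,v_j]$, and let $v_k$ be the last nonzero term. The centralizer of an ideal is an ideal, so
\[
[X,v_j]=-\xi(X)\,v_{j+1}\qquad\mbox{for every }X\in\cM.
\]
Since $\xi(v_j)=0$, the $v_j$ span a commutative homogeneous ideal.

Let $\cG=\R^k\rtimes\cM$, where $e_j$ has degree $j$ and $[X,e_j]=-\xi(X)e_{j+1}$, with $e_{k+1}=0$. This algebra is stratified, and the projection $L$ onto $\cM$ is an h-epimorphism. Write the points of $\G$ as $m\exp(\sum y_je_j)$. On functions of $y$, the field $e_1$ acts as $\partial_{y_1}$ and $X\in W_1$ acts as $\xi(X)T$, where $T=\sum_{j<k}y_j\partial_{y_{j+1}}$. Define
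\[
\varphi_j=T^{k-j}\big(|y_k|^{k+1/2}\big),\qquad w=\sum_{j=1}^k\varphi_jv_j.
\]
The function $\varphi_j$ depends only on $y_j,\ldots,y_k$. It follows that $\cE_Lw=0$. Moreover $w$ is $C^1$ with $dw(0)=0$, while $\varphi_1$ is not $C^2$ near the origin.

Hence $f=L\exp w$ is continuously P-differentiable, with $Df(e)=L$. Near $e$ the restriction of $Df$ to $\cM$ is invertible, so $Df$ is an h-epimorphism. The level set $f^{-1}(e)$ is the $C^1$ graph $m=\exp(-w(y))$, which is not $C^2$.

(3) By (1) and (2), we may assume that $\M$ has step two, that no nonzero real horizontal vector has rank at most one, and that
\[
[X,v]=-\xi(X)\,z
\]
for some nonzero complex $v$, $\xi$ and $z$. The vector $z$ is not a multiple of a real one, and neither is the form $\xi$. Otherwise $\re v$ and $\im v$ would have rank at most one. Thus $\xi:W_1\lra\C$ is onto. Comparing $[\bar v,v]=-\xi(\bar v)z$ with its conjugate, we get $\xi(\bar v)=0$. Also $\xi(v)=0$. So the real and imaginary parts of $v$ and $z$ span a commutative homogeneous ideal on which $\xi$ vanishes.

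On $\C\times\R$, with coordinates $(\zeta,t)$, consider for $c\in\C$ the vector field
\[
T_c:\qquad\dot\zeta=c,\qquad\dot t=\re(4i\zeta\bar\zeta^2c).
\]
We have $[T_1,T_i]=-16|\zeta|^2\partial_t$. Hence these fields generate a nilpotent algebra of step four, whose last layer is spanned by $\partial_t$. The function $s=t+i|\zeta|^4$ takes values in the closed upper half-plane and satisfies $T_cs=4i\zeta\bar\zeta^2c$.

Let $\G$ be the free stratified group of step four on $W_1$, and let $L:\G\lra\M$ be the canonical surjection. The assignment $X\mapsto T_{\xi(X)}$ defines a right action of $\G$. Through the orbit of the origin we regard $\zeta$, $t$ and $s$ as functions on $\G$. Set
\[
\varphi_2=s^{5/2},\qquad\varphi_1=10\,i\,\zeta\bar\zeta^2s^{3/2},\qquad
w=\re(\varphi_1v+\varphi_2z).
\]
Then $w$ is $C^1$ with $dw(e)=0$. Since $X\varphi_2=\xi(X)\varphi_1$, we have $\cE_Lw=0$. So $f=L\exp w$ is a submersion near $e$.

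The level set $S=f^{-1}(e)$ is a $C^1$ submanifold near $e$. It is tangent to $\ker L$ at $e$, and $dt$ does not vanish on $\ker L$. On $S$ we have $\zeta=\xi(L_1)=0$, and therefore $\log L=-\re(t^{5/2}z)$. If $S$ were $C^3$, it would contain a $C^3$ curve through $e$ parametrized by $t$. Along this curve the smooth function $\log L$ would not be $C^3$, a contradiction. $\Box$

\subsection{Image sets}

{\sc Proof of Theorem~\ref{image}.}
We may assume that $x_0=e$. There is an h-homomorphism $p:\M\lra H$ that is the identity on $H$. By the rank theorem of \cite{Mag} and its proof, $S$ is near $e$ the image of a continuously P-differentiable mapping $f$ on an open subset of $H$, such that $p\circ f=\mathrm{Id}$ and $L=Df(e)$ is the inclusion. This mapping is adapted for $E=W_1\cap\ker p$. Its image is a graph over $H$, so $S$ is analytic as soon as $f$ is.

If $(*_\C)$ holds, then $L$ is of finite type and Theorem~\ref{main} applies.

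Assume that $H=\R^k$ and that $(*_\R)$ holds. Near $e$, no $L'=Df(x)$ has a real characteristic. Hence the symbol of the constant coefficient operator $\cE_{L'}$ is injective at every real $\xi\neq0$. A solution with sublinear $w_1$ has polynomial growth, and its Fourier transform is supported at the origin. So it is a polynomial, and $L'$ has the Liouville property. By Proposition~\ref{smooth}, $f$ is smooth.

Since $Df$ is a homomorphism, the $E$-valued function $u-L_1$ solves the system $[\partial_iu,\partial_ju]=0$. Its linearization at $e$ has symbol
\[
v\longmapsto\big(\xi_i[v,Le_j]-\xi_j[v,Le_i]\big)_{i,j},
\]
which is injective on $E$ for real $\xi\neq0$. Apply the adjoint of this constant coefficient operator to the system. We obtain a determined analytic system of second order that is elliptic near $e$. Smooth solutions of such systems are analytic, \cite{Mor}. Thus $u$ is analytic, and so is $f$ by \eqref{lift}.

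Finally, suppose that $v\in W_1\setminus\ch$ commutes with an ideal $\ck$ of codimension one in $\ch$. Then $p(v)$ also commutes with $\ck$, so we may assume that $v\in E$. Take $X\in\ch\cap W_1$ outside $\ck$, and let $\Gamma$ solve
\[
\Gamma^{-1}\dot\Gamma=X+|t|\,v,\qquad\Gamma(0)=e.
\]
On $\ck$ we have $\Ad\Gamma(t)=\Ad\exp(tX)$, since both sides solve the same linear equation. Define $f(k\exp tX)=k\,\Gamma(t)$ for $k\in\exp\ck$. Then
\[
f^{-1}Xf=X+|t|\,v,\qquad f^{-1}Yf=Y\quad\mbox{for }Y\in\ck\cap W_1.
\]
Thus $f$ is continuously P-differentiable, $p\circ f=\mathrm{Id}$, and $Df(e)$ is the inclusion. Its image is a $(\G,\M)$-regular set with tangent cone $H$ at $e$. It is a $C^1$ graph over $H$ whose first layer contains the term $t|t|v/2$, so it is not $C^2$ near $e$. $\Box$

\end{document}
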